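\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\ee}{\varepsilon}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Uniform classification of separable $C(K)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the separable spaces $C(K)$ up to uniform homeomorphism. The main result is that $C(K)$ is uniformly homeomorphic to $C[0,1]$ whenever $K$ is a compact, metrizable space whose $\omega^{th}$ derived set is non-empty. Combined with a theorem of Johnson, Lindenstrauss, and Schechtman, this shows that the $\aleph_1$ isomorphism classes of infinite dimensional, separable $C(K)$ spaces collapse to exactly two uniform classes. We also prove that all of these spaces have uniformly homeomorphic unit spheres. We give applications to complemented subspaces of $C[0,1]$ and to projective tensor products.
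\end{abstract}

\thanks{2020 \textit{Mathematics Subject Classification}. Primary: 46B80, 46B03, 46E15.}
\thanks{\textit{Key words}: Uniform homeomorphism, spaces of continuous functions, Szlenk index.}

\maketitle

\section{Introduction}

The linear classification of the separable spaces $C(K)$ has been complete since the work of Bessaga and Pe\l czy\'{n}ski \cite{BP} and Milutin \cite{Milutin}. Write $\alpha+$ for the ordinal interval $[0,\alpha]$. If $K$ is infinite, compact, and metrizable, then $C(K)$ is isomorphic either to $C[0,1]$ or to one of the spaces $C(\omega^{\omega^\xi}+)$, $\xi<\omega_1$. Samuel's formula $Sz(C(\omega^{\omega^\xi}+))=\omega^{\xi+1}$ from \cite{Samuel} shows that the Szlenk index is a complete isomorphic invariant for this class. Causey, Galego, and Samuel computed the same index for $C(K)\widehat{\otimes}_\pi C(L)$ in \cite{CGS}, and they classified these tensor products for countable $K,L$ in \cite{CGS2}. A basic problem of nonlinear Banach space theory is to decide how much of this ordinal hierarchy can be detected without the linear structure.

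The first level can be detected. Johnson, Lindenstrauss, and Schechtman \cite{JLS} proved in 1996 that a $C(K)$ space which is uniformly homeomorphic to $c_0$ is isomorphic to $c_0$. Godefroy, Kalton, and Lancien showed that embeddability into $c_0$ is a Lipschitz invariant \cite{GKL} and that the condition $Sz(X)\leqslant \omega$ is a uniform invariant \cite{GKL2}. The search for analogues at higher ordinals motivated the notion of $\xi$-asymptotic uniform flatness, as is explained at the end of \cite[Section 5]{CGS}. Under Lipschitz equivalence, Dutrieux \cite{Dutrieux} obtained a universal control of countable Szlenk indices, and Dutrieux and Kalton \cite{DK} showed that nonlinear equivalences of small distortion between $C(K)$ spaces determine $K$. For general uniform homeomorphisms, the classification of the separable $C(K)$ spaces other than $c_0$ remained open. In particular, the question of whether $C[0,1]$ is determined by its uniform structure is recorded as unsolved in \cite[Table 1]{GLZ}. Our main result completes the classification.

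\begin{theorem}\label{main}
Let $K$ be an infinite, compact, metrizable space. Then $C(K)$ is uniformly homeomorphic to exactly one of the spaces $c_0$ and $C[0,1]$. The first case occurs if and only if $Sz(C(K))=\omega$.

In particular, $C(\omega^\omega+)$ is uniformly homeomorphic to $C[0,1]$.
\end{theorem}

Thus $C[0,1]$, which contains every separable Banach space, is uniformly homeomorphic to a $c_0$-saturated space whose dual is $\ell_1$. The first pair of separable, uniformly homeomorphic, non-isomorphic Banach spaces is due to Ribe \cite{Ribe}. Further examples appear in \cite{AL2,JLS,Kalton}, and Lipschitz equivalent examples were recently announced in \cite{OAI}. Theorem \ref{main} shows that the uniform phenomenon occurs among the classical spaces of continuous functions.

The homeomorphisms which we construct are as close to being bi-Lipschitz as one could ask.

\begin{theorem}\label{modulus}
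Let $K$ be a compact, metrizable space with $Sz(C(K))>\omega$, and let $\theta:(0,1]\to [1,\infty)$ be any function such that $\lim_{u\to 0}\theta(u)=\infty$. Then there exist a uniform homeomorphism $\Phi:C(K)\to C[0,1]$ and a constant $C$ such that, for both $\Psi=\Phi$ and $\Psi=\Phi^{-1}$,
\begin{equation}\label{eq:mod}
\|\Psi(x)-\Psi(y)\|\leqslant C\,\theta(\|x-y\|)\,\|x-y\|\qquad\text{whenever }0<\|x-y\|\leqslant 1.
\end{equation}
\end{theorem}

For countable $K$ this is optimal. Indeed, \eqref{eq:mod} with a bounded $\theta$ would make $\Phi$ a Lipschitz equivalence, and Lipschitz equivalences preserve separability of the dual \cite{BJLPS,Dutrieux}.

On bounded sets, the last distinction also disappears. The following complements the theorem of Odell and Schlumprecht \cite{OS} that the infinite dimensional spaces with an unconditional basis and finite cotype all have uniformly homeomorphic unit spheres.

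\begin{theorem}\label{spheres}
For every infinite, compact, metrizable space $K$, the unit sphere of $C(K)$ is uniformly homeomorphic to the unit sphere of $c_0$. The same holds for the closed unit balls.
\end{theorem}

Let us describe the proof. Let $Z$ be the space of continuous functions on the Cantor group. For each $\ee>0$, we find a space $V$ of continuous functions on a countable compactum of finite Cantor-Bendixson index, together with maps $J:Z\to V$ and $r:V\to Z$, such that
\[\|r(v+J(z))-r(v)-z\|\leqslant \ee(\|v\|+\|z\|)\qquad (v\in V,\ z\in Z).\]
The Lipschitz constants of $J$ and $r$ do not depend on $\ee$. Neither map is linear, but this inequality is enough to treat $Z$ as an approximate direct summand of $V$. The map $J$ is built from Aharoni's embedding \cite{Aharoni}. On a prescribed finite number of points at a time, it imitates the embedding of $Z$ into its Lipschitz-free space, and $r$ plays the role of the barycenter map of \cite{GK}. We define $r$ by a supremum over paths, in the spirit of McShane's extension formula, and the group action guarantees that its values are continuous functions. The construction of this pair is the main new ingredient. We then remove the error by successive corrections and absorb $Z$ by a nonlinear form of Pe\l czy\'{n}ski's decomposition method. The use of nonlinear liftings to split a Banach space goes back to Aharoni and Lindenstrauss \cite{AL1}. The final step, in which a path of homogeneous maps is glued along spheres, is Ribe's method \cite{Ribe} as developed in \cite{AL2}, \cite[Chapter 10]{BL}, and \cite{Kalton}. We prove the version which we need.

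We work with real scalars. The three theorems also hold for complex scalars, since for infinite, metrizable $K$ the complex space $C(K)$ is isomorphic over $\rr$ to the real one. Finite direct sums and products carry the maximum norm, $B_X$ and $S_X$ are the closed unit ball and the unit sphere of $X$, and $X\cong Y$ means that $X$ and $Y$ are linearly isomorphic. We write $K^{(\xi)}$ for the $\xi^{th}$ derived set of $K$, and $CB(K)$ for the least $\xi$ such that $K^{(\xi)}=\varnothing$, if there is one. Section $2$ defines splittings, regular families, and the relations $\approx$ and $\sim$. The maps $J$ and $r$ are constructed in Section $3$, and the error is removed in Section $4$. Section $5$ is needed only for Theorem \ref{spheres}. The three theorems are proved in Section $6$, and Section $7$ contains the applications.

\section{Homogeneous maps and families}

\subsection{Homogeneous maps}

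A \emph{cone} is a non-empty subset of a Banach space which is closed under multiplication by non-negative scalars. A map $F$ between cones is \emph{homogeneous} if $F(ax)=aF(x)$ for all $x$ and all $a\geqslant 0$. If $F$ is a homogeneous bijection, its \emph{normalization} is given by $\widehat{F}(0)=0$ and
\[\widehat{F}(x)=\|x\|\,F(x)/\|F(x)\|\qquad (x\neq 0).\]
We will use the elementary inequality
\begin{equation}\label{eq:radial}
\Bigl\|\frac{x}{\|x\|}-\frac{y}{\|y\|}\Bigr\|\leqslant \frac{2\|x-y\|}{\|x\|}\qquad (x,y\neq 0).
\end{equation}

\begin{lemma}\label{normalize}
Let $F,G$ be homogeneous bijections from one cone onto another.
\begin{enumerate}[(i)]
\item $\widehat{F}$ is a norm preserving, homogeneous bijection, and its inverse is the normalization of $F^{-1}$.
\item If $\|x\|\leqslant M\|F(x)\|$ for all $x$, then for all $x,y$,
\[\|\widehat{F}(x)-\widehat{G}(y)\|\leqslant \|x-y\|+2M\|F(x)-G(y)\|.\]
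\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ For $x\neq 0$, the vector $F^{-1}(\widehat{F}(x))$ is a positive multiple of $x$, and $\|\widehat{F}(x)\|=\|x\|$. So the normalization of $F^{-1}$ sends $\widehat{F}(x)$ to $x$. The same holds with $F$ and $F^{-1}$ interchanged.

$(ii)$ If $x=0$ or $y=0$, the left side equals $\|x-y\|$. Otherwise it is at most
\[\|x\|\,\Bigl\|\frac{F(x)}{\|F(x)\|}-\frac{G(y)}{\|G(y)\|}\Bigr\|+\bigl|\|x\|-\|y\|\bigr|,\]
and we apply \eqref{eq:radial}.
\end{proof}

For Banach spaces $X,Y$, we write $X\approx Y$ if there is a homogeneous bijection $F:X\to Y$ such that $F$ and $F^{-1}$ are uniformly continuous on bounded sets. By homogeneity, $F$ and $F^{-1}$ are then bounded on the unit balls. Lemma \ref{normalize} shows that $\widehat{F}$ restricts to uniform homeomorphisms $B_X\to B_Y$ and $S_X\to S_Y$. The relation $\approx$ is an equivalence relation, it holds between isomorphic spaces, and $X\approx Y$ implies $E\oplus X\approx E\oplus Y$ for every Banach space $E$.

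Let $W,Z$ be Banach spaces. A \emph{splitting of $W$ over $Z$} is a triple of homogeneous maps $\rho:W\to Z$ and $T^+,T^-:Z\oplus W\to W$, each bounded on the unit ball, such that
\begin{equation}\label{eq:split}
T^{-\sigma}(z,T^\sigma(z,w))=w\qquad\text{and}\qquad \rho(T^\sigma(z,w))=\rho(w)+\sigma z
\end{equation}
for all $z\in Z$, all $w\in W$, and both signs $\sigma$.

\begin{lemma}\label{shift}
Let $(\rho,T^+,T^-)$ be a splitting of $W$ over $Z$. Then the formula
\[\Sigma(z,(w_k)_{k=1}^\infty)=\bigl(T^+(z_{k-1},T^-(z_k,w_k))\bigr)_{k=1}^\infty,\qquad z_0=z,\quad z_k=\rho(w_k),\]
defines a homogeneous bijection $\Sigma:Z\oplus c_0(W)\to c_0(W)$. Its inverse is
\[\Sigma'((u_k)_{k=1}^\infty)=\Bigl(y_0,\bigl(T^+(y_k,T^-(y_{k-1},u_k))\bigr)_{k=1}^\infty\Bigr),\qquad y_k=\rho(u_{k+1}).\]
\end{lemma}

\begin{proof}
Both formulas produce null sequences, because $\rho$ and $T^\pm$ are homogeneous and bounded on the unit ball. Suppose that $(u_k)=\Sigma(z,(w_k))$. The second identity in \eqref{eq:split} gives $\rho(u_k)=z_{k-1}$, so $y_k=z_k$ for all $k\geqslant 0$. Two applications of the first identity now give $\Sigma'((u_k))=(z,(w_k))$. Conversely, suppose that $(z,(w_k))=\Sigma'((u_k))$. Then $z=y_0$ and $\rho(w_k)=\rho(u_k)-y_{k-1}+y_k=y_k$. So again $z_k=y_k$ for all $k\geqslant 0$, and $\Sigma(z,(w_k))=(u_k)$.
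\end{proof}

\subsection{Families}

For the rest of the paper, we fix a function $\theta$ as in Theorem \ref{modulus}. Let $\ee_{-1}=1$, and choose $\ee_0,\ee_1,\ldots$ such that
\begin{equation}\label{eq:eps}
0<\ee_k\leqslant \frac{\ee_{k-1}}{k+4}\qquad\text{and}\qquad \theta(u)\geqslant (k+1)!\ \text{ for all } u\in (0,\ee_k].
\end{equation}
The second condition also holds for $k=-1$. Note that $\ee_0\leqslant 1/4$, that $\ee_{k+j}\leqslant 4^{-j}\ee_k$ for $j\geqslant 0$, and that $\lim_k C^k\ee_k=0$ for every $C$.

A family $(F_t)_{t\geqslant 0}$ of homogeneous maps from a Banach space $X$ to a Banach space $Y$ is called \emph{regular} if there is a constant $C\geqslant 1$ such that
\begin{equation}\label{eq:reg}
\|F_s(x)-F_t(y)\|\leqslant C^{k+1}\bigl(\|x-y\|+|s-t|+\ee_{n+k}\bigr)
\end{equation}
for all integers $n,k\geqslant 0$, all $s,t\in [n,n+1]$, and all $x,y\in B_X$. By homogeneity, for arbitrary $x,y\in X$ we then have
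\begin{equation}\label{eq:reg2}
\|F_s(x)-F_t(y)\|\leqslant C^{k+1}\bigl(\|x-y\|+(|s-t|+\ee_{n+k})\max\{\|x\|,\|y\|\}\bigr).
\end{equation}
In particular, $\|F_t(x)\|\leqslant 2C\|x\|$, and each $F_t$ is uniformly continuous on bounded sets. We write $X\sim Y$ if there is a regular family of bijections $F_t:X\to Y$ such that $(F_t^{-1})_{t\geqslant 0}$ is also regular.

\begin{proposition}\label{stable}
Let $F_t:X\to Y$, $t\geqslant 0$, be a regular family.
\begin{enumerate}[(i)]
\item If $G_t:X\to Y_1$ is a regular family, so is $(F_t,G_t):X\to Y\oplus Y_1$.
\item If $G_t:Y\to Y_1$ is a regular family, so is $G_t\circ F_t$.
\item Let $E(X)$ denote $c_0(X)$, or $C(M,X)$ for a compact, Hausdorff space $M$, or the Bochner space $L_p(\mu,X)$ for a measure $\mu$ and $1\leqslant p<\infty$. Then the maps $f\mapsto F_t\circ f$ form a regular family from $E(X)$ to $E(Y)$.
\end{enumerate}
\end{proposition}

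\begin{proof}
Item $(i)$ is immediate.

$(ii)$ Let $C$ be a constant for both families. For $n,k,s,t,x,y$ as in \eqref{eq:reg}, put $\delta=\|x-y\|+|s-t|+\ee_{n+k}$. The vectors $F_s(x)$ and $F_t(y)$ have norm at most $2C$, so \eqref{eq:reg2} gives
\[\|G_s(F_s(x))-G_t(F_t(y))\|\leqslant C^{k+1}(C^{k+1}\delta+2C\delta)\leqslant (3C^2)^{k+1}\delta.\]

$(iii)$ Since $F_t$ is continuous and $\|F_t(x)\|\leqslant 2C\|x\|$, composition with $F_t$ maps $E(X)$ into $E(Y)$. Apply \eqref{eq:reg2} at each point, bound the maximum by the sum, and take norms. This yields \eqref{eq:reg} with $2C$ in place of $C$.
\end{proof}

A bounded, linear operator, viewed as a constant family, is regular. It follows that $\sim$ is an equivalence relation which holds between isomorphic spaces, and that $X\sim Y$ implies $E\oplus X\sim E\oplus Y$ for every Banach space $E$. We next glue a regular family into a single map.

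\begin{proposition}\label{glue}
If $X\sim Y$, then there is a uniform homeomorphism $\Phi:X\to Y$ such that $\Phi$ and $\Phi^{-1}$ satisfy \eqref{eq:mod} for some constant.
\end{proposition}

\begin{proof}
Let $(F_t)_{t\geqslant 0}$ witness that $X\sim Y$. There is an $M$ such that $\|x\|/M\leqslant \|F_t(x)\|\leqslant M\|x\|$ for all $t$ and $x$. By Lemma \ref{normalize}, we may therefore pass to the normalizations and assume that each $F_t$ preserves norms. For a vector $x$ in either space, let $t(x)=\log_2(1+\|x\|)$. Then $\Phi(x)=F_{t(x)}(x)$ is a bijection with inverse $\Phi^{-1}(y)=F_{t(y)}^{-1}(y)$. By symmetry, it is enough to estimate $\Phi$.

Let $A_n=\{x\in X: 2^n-1\leqslant \|x\|\leqslant 2^{n+1}-1\}$. If $x,y\in A_n$, then $t(x),t(y)\in [n,n+1]$ and $|t(x)-t(y)|\leqslant 2^{1-n}\|x-y\|$. By \eqref{eq:reg2}, for every $k\geqslant 0$,
\[\|\Phi(x)-\Phi(y)\|\leqslant C^{k+1}(5\|x-y\|+2^{n+1}\ee_{n+k})\leqslant C^{k+1}(5\|x-y\|+2\ee_k).\]
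Now let $x,y\in X$ be arbitrary with $\|x-y\|\leqslant 1$. These points lie in the same set $A_n$ or in two consecutive ones. In the latter case, the segment joining them contains a point belonging to both sets. In either case,
\[\|\Phi(x)-\Phi(y)\|\leqslant 5C^{k+1}(\|x-y\|+\ee_k)\qquad (k\geqslant 0).\]
Since $C^k\ee_k\to 0$, the map $\Phi$ is uniformly continuous. If $u=\|x-y\|\in (0,1]$, choose $k\geqslant 0$ such that $\ee_k<u\leqslant \ee_{k-1}$. Then \eqref{eq:eps} gives
\[\|\Phi(x)-\Phi(y)\|\leqslant 10\,C^{k+1}u\leqslant 10\,Ce^C k!\,u\leqslant 10\,Ce^C\theta(u)\,u.\qedhere\]
\end{proof}

\section{Some special compact spaces}

From now on, $\Delta=(\mathbb{Z}/2\mathbb{Z})^\nn$ is the Cantor group and $Z=C(\Delta)$. For $g\in\Delta$ and $z\in Z$, let $(\tau_gz)(g')=z(g+g')$. Each $\tau_g$ is a linear isometry which is its own inverse.

We begin with a version of Aharoni's embedding which commutes with translations. For $n\in\nn=\{1,2,\ldots\}$, let $D_n$ be the set of those functions in $S_Z$ which depend only on the first $n$ coordinates and take their values in $2^{-n}\mathbb{Z}$. These sets are finite, increasing, and translation invariant, and $D=\bigcup_n D_n$ is dense in $S_Z$. For $a\in D$, let $n(a)$ be the least $n$ such that $a\in D_n$. Let $d_a(z)=\dist(z,D_{n(a)-1})$ if $n(a)>1$, and let $d_a(z)=1$ if $n(a)=1$. Put $I=D\times \nn$, and let $\Delta$ act on $I$ by $g\cdot(a,j)=(\tau_ga,j)$. For $z\in S_Z$, define $A_z:I\to[0,1]$ by
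\[A_z(a,j)=\min\bigl\{(2^{1-j}-\|z-a\|)^+,\ d_a(z)\bigr\}.\]

\begin{lemma}\label{aharoni}
Let $y,z\in S_Z$.
\begin{enumerate}[(i)]
\item $A_z\in c_0(I)$ and $\|A_y-A_z\|\leqslant \|y-z\|$.
\item There is an $i\in I$ such that $|A_y(i)-A_z(i)|\geqslant \|y-z\|/6$.
\item $A_{\tau_gz}(i)=A_z(g\cdot i)$ for all $g\in\Delta$ and $i\in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ Each coordinate is a $1$-Lipschitz function of $z$. If $A_z(a,j)\geqslant\delta>0$, then $2^{1-j}\geqslant \delta$ and $d_a(z)\geqslant \delta$. Since $\lim_n\dist(z,D_n)=0$, only finitely many pairs $(a,j)$ have these properties.

$(ii)$ We may assume $y\neq z$. Since $\|y-z\|\leqslant 2$, there is a $j\in\nn$ such that $3\cdot 2^{-j}\leqslant \|y-z\|<6\cdot 2^{-j}$. Among all $a\in D$ with $\|y-a\|\leqslant 2^{-j}$, choose one for which $n(a)$ is minimal. Then $d_a(y)\geqslant 2^{-j}$, so $A_y(a,j)\geqslant 2^{-j}$. On the other hand, $\|z-a\|\geqslant 2^{1-j}$, so $A_z(a,j)=0$.

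$(iii)$ We have $\|\tau_gz-a\|=\|z-\tau_ga\|$, and the invariance of the sets $D_n$ gives $d_a(\tau_gz)=d_{\tau_ga}(z)$.
\end{proof}

Let $I_\infty=I\cup\{\infty\}$ be the one-point compactification of the discrete set $I$. Setting $A_z(\infty)=0$ makes $A_z$ continuous on $I_\infty$. We also set $g\cdot\infty=\infty$. The resulting action $\Delta\times I_\infty\to I_\infty$ is continuous, because each point of $I$ is fixed by an open subgroup of $\Delta$, and $I$ is the increasing union of the finite, invariant sets $D_n\times\{1,\ldots,n\}$.

Fix $N\in\nn$, and give the cube $[0,1]^{N\times N}$ the maximum metric. By the Arzel\`{a}-Ascoli theorem, the set of all $6$-Lipschitz functions from this cube into $[-1,1]$ contains a finite subset $\mathcal{F}_N$ which is $1/N$-dense in it for the supremum norm. Give $\mathcal{F}_N$ the discrete topology and define
\[K_N=\mathcal{F}_N\times (I_\infty)^{N\times N}.\]
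This is a countable, compact, Hausdorff space with $CB(K_N)=N^2+1$. The group $\Delta$ acts continuously on it by $g\cdot(f,(i_{pq}))=(f,(g\cdot i_{pq}))$. For $v\in C(K_N)$, let $(\tau_gv)(s)=v(g\cdot s)$. These are linear isometries of $C(K_N)$. By compactness, $g\mapsto\tau_gv$ is norm continuous for each $v$.

\begin{proposition}\label{propJ}
There is a homogeneous map $J:Z\to C(K_N)$ with the following properties.
\begin{enumerate}[(i)]
\item $J$ is $13$-Lipschitz, and $\|J(z)\|\leqslant \|z\|$ for all $z\in Z$.
\item $J(\tau_gz)=\tau_gJ(z)$ for all $g\in\Delta$ and $z\in Z$.
\item For any $z_1,\ldots,z_N\in Z$, there is an $s\in K_N$ such that
\[|J(z_l)(s)-z_l(0)|\leqslant \|z_l\|/N\qquad (1\leqslant l\leqslant N).\]
\end{enumerate}
\end{proposition}

\begin{proof}
For $z\in S_Z$, define
\[J(z)(f,(i_{pq}))=f\bigl((A_z(i_{pq}))_{p,q=1}^N\bigr).\]
This is a continuous function on $K_N$ of norm at most $1$, and $J$ is $6$-Lipschitz on $S_Z$ by Lemma \ref{aharoni}$(i)$. Extend $J$ to $Z$ by homogeneity. For non-zero $y,z\in Z$, \eqref{eq:radial} yields
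\[\|J(y)-J(z)\|\leqslant 6\|y\|\,\Bigl\|\frac{y}{\|y\|}-\frac{z}{\|z\|}\Bigr\|+\bigl|\|y\|-\|z\|\bigr|\leqslant 13\|y-z\|.\]
This proves $(i)$, and $(ii)$ follows from Lemma \ref{aharoni}$(iii)$.

In $(iii)$, zero vectors impose no condition, so by homogeneity we may assume that $z_1,\ldots,z_N\in S_Z$. For each pair $p,q$, let $i_{pq}\in I$ be given by Lemma \ref{aharoni}$(ii)$ for $z_p,z_q$. The points $x_l=(A_{z_l}(i_{pq}))_{p,q=1}^N$ of the cube then satisfy
\[|z_p(0)-z_q(0)|\leqslant \|z_p-z_q\|\leqslant 6\|x_p-x_q\|.\]
Therefore the function
\[f_0(x)=\max\Bigl\{-1,\ \max_{1\leqslant l\leqslant N}\bigl(z_l(0)-6\|x-x_l\|\bigr)\Bigr\},\]
which is $6$-Lipschitz and has values in $[-1,1]$, satisfies $f_0(x_l)=z_l(0)$ for every $l$. Choose $f\in\mathcal{F}_N$ within $1/N$ of $f_0$, and let $s=(f,(i_{pq}))$.
\end{proof}

Item $(iii)$ controls only $N$ vectors at a time. In the next proof we handle paths of arbitrary length, at the cost of a small charge for each step.

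\begin{proposition}\label{propr}
With $J$ as in Proposition \ref{propJ}, there is a homogeneous, $1$-Lipschitz map $r:C(K_N)\to Z$ such that for all $v\in C(K_N)$, $z\in Z$, and $\sigma=\pm1$,
\[\|r(v+\sigma J(z))-r(v)-\sigma z\|\leqslant \frac{3}{N}(\|v\|+\|z\|).\]
\end{proposition}

\begin{proof}
By a \emph{path to} $v\in C(K_N)$, we mean a finite sequence $\pi=(v_i,z_i,\sigma_i)_{i=1}^n$ such that $n\geqslant 1$, $v_i\in C(K_N)$, $z_i\in Z$, $\sigma_i=\pm1$, and $v_n=v$. We put $v_0=0$ and define
\[\beta_i=\sigma_iz_i(0)-\frac{\|z_i\|}{N}-\|v_i-v_{i-1}-\sigma_iJ(z_i)\|,\qquad \text{val}(\pi)=\sum_{i=1}^n\Bigl(\beta_i-\frac{2}{N}\|v_{i-1}\|\Bigr).\]

We claim that $\text{val}(\pi)\leqslant \|v\|$. Suppose that $0\leqslant p<q\leqslant n$ and $q-p\leqslant N$. Apply Proposition \ref{propJ}$(iii)$ to $z_{p+1},\ldots,z_q$, padded with zeros if necessary, to obtain $s\in K_N$. For $p<i\leqslant q$,
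\[\beta_i\leqslant \sigma_iJ(z_i)(s)-|v_i(s)-v_{i-1}(s)-\sigma_iJ(z_i)(s)|\leqslant v_i(s)-v_{i-1}(s).\]
Summing, we obtain
\begin{equation}\label{eq:block}
\sum_{i=p+1}^q\beta_i\leqslant \|v_p\|+\|v_q\|.
\end{equation}
For $1\leqslant c\leqslant N$, let $R_c=\{0<i<n: i\equiv c \pmod N\}$. Consecutive members of $\{0\}\cup R_c\cup\{n\}$ differ by at most $N$. Adding the corresponding inequalities \eqref{eq:block} gives
\[\sum_{i=1}^n\beta_i\leqslant \|v\|+2\sum_{i\in R_c}\|v_i\|.\]
Averaging over $c$ gives $\sum_{i=1}^n\beta_i\leqslant \|v\|+\frac{2}{N}\sum_{i=1}^{n-1}\|v_i\|$, which is the claim.

Define
\[h(v)=\sup\{\text{val}(\pi): \pi\text{ is a path to }v\}.\]
The claim and the one-step path $(v,0,1)$ show that $|h(v)|\leqslant \|v\|$. Multiplying all $v_i$ and $z_i$ by a positive scalar multiplies the value of a path by that scalar, so $h$ is homogeneous. Replacing the last point $v_n=v$ of a path by $v'$ affects only $\beta_n$, and changes it by at most $\|v-v'\|$. Hence $h$ is $1$-Lipschitz.

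Appending the step $(v+\sigma J(z),z,\sigma)$ to a path to $v$ shows that
\[h(v+\sigma J(z))\geqslant h(v)+\sigma z(0)-\frac{\|z\|}{N}-\frac{2}{N}\|v\|.\]
The same inequality, applied to $v+\sigma J(z)$ and $-\sigma$, gives
\[h(v)\geqslant h(v+\sigma J(z))-\sigma z(0)-\frac{\|z\|}{N}-\frac{2}{N}(\|v\|+\|z\|).\]
Together these yield
\begin{equation}\label{eq:h}
|h(v+\sigma J(z))-h(v)-\sigma z(0)|\leqslant \frac{3}{N}(\|v\|+\|z\|).
\end{equation}

Finally, for $v\in C(K_N)$ and $g\in \Delta$, let
\[r(v)(g)=h(\tau_gv).\]
Since $g\mapsto \tau_gv$ is norm continuous, $r(v)\in C(\Delta)=Z$. The map $r$ is homogeneous and $1$-Lipschitz because $h$ is. By Proposition \ref{propJ}$(ii)$,
\[r(v+\sigma J(z))(g)=h(\tau_gv+\sigma J(\tau_gz)).\]
Since $(\tau_gz)(0)=z(g)$, the required estimate is \eqref{eq:h} applied to $\tau_gv$ and $\tau_gz$, for each $g\in\Delta$.
\end{proof}

\section{Exact splittings}

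For each integer $i\geqslant 0$, fix an integer $N_i\geqslant 3/\ee_i$, and let
\[V_i=C(K_{N_i})\oplus c_0,\qquad W=\Bigl(\bigoplus_{i=0}^\infty V_i\Bigr)_{c_0}.\]
The summands $c_0$ are included for use in Section $6$. Compose the maps of Propositions \ref{propJ} and \ref{propr} with the inclusion of $C(K_{N_i})$ into $V_i$ and the projection of $V_i$ onto $C(K_{N_i})$. This gives homogeneous maps $J_i:Z\to V_i$ and $r_i:V_i\to Z$ such that $\Lip(J_i)\leqslant 13$, $\|J_i(z)\|\leqslant\|z\|$, $\Lip(r_i)\leqslant 1$, and
\begin{equation}\label{eq:approx}
\|r_i(v+\sigma J_i(z))-r_i(v)-\sigma z\|\leqslant \ee_i(\|v\|+\|z\|)\qquad (v\in V_i,\ z\in Z,\ \sigma=\pm1).
\end{equation}

We will use each coordinate of $W$ to correct the error left by the preceding ones. The parameter $t$ determines the coordinate at which this process begins. For $t\geqslant 0$, let
\[\gamma_i(t)=\min\{1,(i+1-t)^+\},\qquad a_i(t)=2^{i-t}\gamma_i(t),\qquad b_i(t)=2^{t-i}\gamma_i(t).\]
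Direct computation shows that on the interval $[n,n+1]$,
\begin{enumerate}[(a)]
\item $\gamma_i=0$ for $i<n$ and $\gamma_i=1$ for $i>n$,
\item $b_i\leqslant 1$ and $a_ib_i=\gamma_i^2\leqslant 1$ for all $i$,
\item $a_{n+j}\leqslant 2^j$ and $\Lip(a_{n+j})\leqslant 2^{j+1}$ for all $j\geqslant 0$,
\item $b_{n+j}\leqslant 2^{1-j}$ and $\Lip(b_{n+j})\leqslant 2^{1-j}$ for all $j\geqslant 0$.
\end{enumerate}
For $w=(w_i)_{i=0}^\infty\in W$, define
\[\rho_t(w)=\sum_{i=0}^\infty b_i(t)r_i(w_i).\]
Given also $z\in Z$ and a sign $\sigma$, let $z_0=z$ and define recursively
\begin{equation}\label{eq:rec}
w_i'=w_i+\sigma a_i(t)J_i(z_i),\qquad z_{i+1}=z_i-\sigma b_i(t)\bigl(r_i(w_i')-r_i(w_i)\bigr).
\end{equation}
We put $T_t^\sigma(z,w)=(w_i')_{i=0}^\infty$. For fixed $t$ and $\sigma$, the vectors $z_i$ and $w_i'$ are homogeneous functions of $(z,w)$, and $w_i'$ depends only on $z,w_0,\ldots,w_i$.

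\begin{lemma}\label{estimates}
Fix a sign $\sigma$ and an integer $n\geqslant 0$. Regard $z_i$ and $w_i'$ as functions of $(t,(z,w))\in [n,n+1]\times B_{Z\oplus W}$, where this product carries the sum of the two metrics.
\begin{enumerate}[(i)]
\item $w_i'=w_i$ for $i<n$.
\item For $j\geqslant 2$, $\|z_{n+j}\|\leqslant 3\ee_{n+j-1}$ and $\|w'_{n+j}-w_{n+j}\|\leqslant 3\cdot 2^j\ee_{n+j-1}$.
\item For $j\geqslant 0$, $\Lip(w'_{n+j})\leqslant 18\cdot 86^j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item $(i)$ follows from (a), which also gives $z_i=z$ for $i\leqslant n$.

$(ii)$ Apply \eqref{eq:approx} to $w_i$ and $a_i(t)z_i$, and multiply by $b_i(t)$. By (b),
\[\|z_{i+1}-(1-\gamma_i(t)^2)z_i\|\leqslant \ee_i(\|w_i\|+\|z_i\|).\]
For $i=n$, this gives $\|z_{n+1}\|\leqslant 1+2\ee_n\leqslant 2$. For $i>n$ we have $\gamma_i(t)=1$, so induction gives $\|z_{i+1}\|\leqslant 3\ee_i\leqslant 2$. Item $(ii)$ now follows from (c). We have also shown that $\|z_i\|\leqslant 2$ for all $i$.

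$(iii)$ Let $\Lambda_j=\Lip(z_{n+j})$, so that $\Lambda_0\leqslant 1$. By \eqref{eq:rec} and (c),
\[\Lip(w'_{n+j})\leqslant 1+2\cdot 2^{j+1}+13\cdot 2^j\Lambda_j\leqslant 2^j(5+13\Lambda_j).\]
The function $r_{n+j}(w'_{n+j})-r_{n+j}(w_{n+j})$ is therefore $2^j(6+13\Lambda_j)$-Lipschitz, and its norm is at most $\|w'_{n+j}-w_{n+j}\|\leqslant 2^{j+1}$. By (d),
\[\Lambda_{j+1}\leqslant \Lambda_j+2^{1-j}\cdot 2^{j+1}+2^{1-j}\cdot 2^j(6+13\Lambda_j)=16+27\Lambda_j.\]
It follows that $\Lambda_j\leqslant 43^j$, and hence that $\Lip(w'_{n+j})\leqslant 18\cdot 86^j$.
\end{proof}

\begin{proposition}\label{exact}
For each $t\geqslant 0$, $(\rho_t,T_t^+,T_t^-)$ is a splitting of $W$ over $Z$. Moreover, the families $(\rho_t)_{t\geqslant 0}$, $(T^+_t)_{t\geqslant 0}$, and $(T^-_t)_{t\geqslant 0}$ are regular.
\end{proposition}

\begin{proof}
By Lemma \ref{estimates}$(ii)$ and homogeneity, $\|z_i\|\to0$ and $\|w_i'-w_i\|\to 0$. In particular, $w'=T_t^\sigma(z,w)$ belongs to $W$, and
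\[\rho_t(w')-\rho_t(w)=\sum_{i=0}^\infty\sigma(z_i-z_{i+1})=\sigma z.\]
The equations \eqref{eq:rec} remain true if we replace $\sigma$ by $-\sigma$ and interchange $w_i$ with $w_i'$. By induction on $i$, the recursion defining $T_t^{-\sigma}(z,w')$ therefore produces the same vectors $z_i$, and its output is $w$. This proves \eqref{eq:split}.

It remains to prove regularity, which includes boundedness on the unit ball. By (a) and (d), for $s,t\in [n,n+1]$ and $u,w\in B_W$,
\[\|\rho_s(u)-\rho_t(w)\|\leqslant 4(\|u-w\|+|s-t|).\]
Now fix $k\geqslant 0$. By Lemma \ref{estimates}$(i)$ and $(iii)$, the coordinates $w_i'$ with $i\leqslant n+k+1$ are $18\cdot 86^{k+1}$-Lipschitz on $[n,n+1]\times B_{Z\oplus W}$. For $j\geqslant k+2$, Lemma \ref{estimates}$(ii)$ gives
\[\|w'_{n+j}-w_{n+j}\|\leqslant 3\cdot 2^j\cdot 4^{k+1-j}\ee_{n+k}\leqslant 3\cdot 2^k\ee_{n+k}.\]
Consequently, for $s,t\in[n,n+1]$ and $x,y\in B_{Z\oplus W}$,
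\[\|T_s^\sigma(x)-T_t^\sigma(y)\|\leqslant 18\cdot 86^{k+1}(\|x-y\|+|s-t|)+6\cdot 2^k\ee_{n+k}.\]
So \eqref{eq:reg} holds with $C=18\cdot 86$.
\end{proof}

\section{Maps on $c_0$}

Each space $V_i$ is isomorphic to $c_0$, but the isomorphism constants are unbounded. In this section we find norm preserving homeomorphisms $V_i\to c_0$ whose Lipschitz constants are bounded in one direction. Let $c_0^+$ denote the cone of non-negative sequences in $c_0$. By re-indexing coordinates, we identify $c_0(c_0)$ with $c_0$. In the same way, we identify $[0,\infty)\times c_0^+$, $c_0^+\times c_0^+$, and the cone $c_0(c_0^+)$ of null sequences in $c_0^+$ with $c_0^+$.

The formula in the first lemma is a discrete relative of Pitman's $2M-X$ transformation \cite{Pitman}.

\begin{lemma}\label{pitman}
There is a homogeneous, bi-Lipschitz bijection $P:[0,\infty)\times c_0^+\to c_0$ such that for every $\ell\geqslant 0$,
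\[P([0,\ell]\times c_0^+)=\{y\in c_0: y_n\geqslant -\ell\text{ for all }n\}.\]
\end{lemma}

\begin{proof}
For $x=(x_0,(x_n)_{n=1}^\infty)\in [0,\infty)\times c_0^+$ and $y\in c_0$, put
\[m_n=\min_{0\leqslant k\leqslant n}x_k\qquad\text{and}\qquad \mu_n=\sup_{k>n}(-y_k)\qquad (n\geqslant 0).\]
Both sequences decrease to $0$. Define $Q(y)_0=\mu_0$ and, for $n\geqslant 1$,
\[P(x)_n=x_n-m_n-m_{n-1},\qquad Q(y)_n=y_n+\mu_n+\mu_{n-1}.\]
The maps $P$ and $Q$ are homogeneous and $3$-Lipschitz. Since $y_n+\mu_{n-1}\geqslant 0$, the map $Q$ takes its values in $[0,\infty)\times c_0^+$. To see that $P$ and $Q$ are mutually inverse, it suffices to show that $m_n=\mu_n$ for all $n$ whenever $y=P(x)$ or $x=Q(y)$.

Suppose that $y=P(x)$. For $k>n$, we have $-y_k\leqslant m_{k-1}\leqslant m_n$, so $0\leqslant\mu_n\leqslant m_n$. If $m_n>0$, let $k>n$ be the first index such that $x_k\leqslant m_n$. Then $m_{k-1}=m_n$ and $m_k=x_k$, so $-y_k=m_n$. Thus $\mu_n=m_n$.

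Suppose that $x=Q(y)$. Then $m_0=\mu_0$. For $n\geqslant 1$ we have $x_n\geqslant \mu_n$. Equality holds if $\mu_n<\mu_{n-1}$, because in that case $\mu_{n-1}=-y_n$. Hence $\min\{\mu_{n-1},x_n\}=\mu_n$, and $m_n=\mu_n$ follows by induction.

The last assertion holds because $Q(y)_0=\sup_k(-y_k)$.
\end{proof}

\begin{lemma}\label{box}
Let $\Gamma=\{(\ell,y)\in [0,\infty)\times c_0^+:\|y\|\leqslant \ell\}$. There is a homogeneous, bi-Lipschitz bijection $H:\Gamma\times c_0^+\to [0,\infty)\times c_0$ of the form $H(\ell,y,e)=(\ell,H_0(\ell,y,e))$.
\end{lemma}

\begin{proof}
Let $\Gamma'=\{(\ell,u)\in[0,\infty)\times c_0: u_n\geqslant -\ell\text{ for all }n\}$. We view a member $e$ of $c_0^+$ as a sequence $(e_k)_{k=1}^\infty\in c_0(c_0^+)$. By Lemma \ref{pitman},
\[H_1(\ell,y,e)=\bigl(\ell,(P(y_k,e_k))_{k=1}^\infty\bigr)\]
is a homogeneous, bi-Lipschitz bijection of $\Gamma\times c_0^+$ onto $\Gamma'$. Next, for $(\ell,u,e)\in\Gamma'\times c_0^+$, let
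\[H_2(\ell,u,e)=\bigl(\ell,(x_k)_{k=1}^\infty\bigr),\qquad x_k=P(\ell+u_k,e_k)-P(\ell,0).\]
For any $\ell\geqslant 0$ and $x_k\in c_0$, this equation has the unique solution
\[(u_k,e_k)=P^{-1}(x_k+P(\ell,0))-(\ell,0)\in [-\ell,\infty)\times c_0^+.\]
Since $P$ is bi-Lipschitz, $\|x_k\|\to 0$ if and only if $\|(u_k,e_k)\|\to 0$. The two formulas show that $H_2$ is a homogeneous, bi-Lipschitz bijection of $\Gamma'\times c_0^+$ onto $[0,\infty)\times c_0$. Identifying $c_0^+$ with $c_0^+\times c_0^+$, we take $H(\ell,y,e,e')=H_2(H_1(\ell,y,e),e')$.
\end{proof}

\begin{proposition}\label{squeeze}
There is an absolute constant $\kappa$ with the following property. For every Banach space $X\cong c_0$, there is a norm preserving, homogeneous, bi-Lipschitz bijection $\phi:X\oplus c_0\to c_0$ such that $\Lip(\phi)\leqslant\kappa$.
\end{proposition}

\begin{proof}
Compose an isomorphism of $X$ onto $c_0$ with $P^{-1}$, and normalize. By Lemma \ref{normalize}, this gives a norm preserving, homogeneous, bi-Lipschitz bijection $U:X\to c_0^+$. Let $\eta=1/\Lip(U)\leqslant 1$. The map
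\[(x,s)\mapsto\bigl(\eta(s+\|x\|),\eta U(x)\bigr)\]
is a $2$-Lipschitz bijection of $X\times[0,\infty)$ onto $\Gamma$. Its inverse, which sends $(\ell,y)$ to $(U^{-1}(y/\eta),(\ell-\|y\|)/\eta)$, is also Lipschitz. By Lemma \ref{box},
\[\psi(x,s,e)=\Bigl(s+\|x\|,\ H_0\bigl(\eta(s+\|x\|),\eta U(x),e\bigr)\Bigr)\]
is a homogeneous, bi-Lipschitz bijection of $X\times[0,\infty)\times c_0^+$ onto $[0,\infty)\times c_0$. We have $\Lip(\psi)\leqslant 2\max\{1,\Lip(H)\}$. Since $\eta\leqslant 1$, we also have
\[\max\{\|x\|,s\}\leqslant \|\psi(x,s,e)\|\qquad\text{and}\qquad \|e\|\leqslant \Lip(H^{-1})\|\psi(x,s,e)\|.\]
None of these bounds depends on $X$.

By Lemma \ref{pitman}, there are homogeneous, bi-Lipschitz bijections of $[0,\infty)\times c_0^+$ onto $c_0$ and of $c_0$ onto $c_0^+$. Hence there is also one of $[0,\infty)\times c_0$ onto $c_0$. Composing $\psi$ with these fixed maps, we obtain a homogeneous, bi-Lipschitz bijection $F:X\oplus c_0\to c_0$ such that $\Lip(F)\leqslant M$ and $\|v\|\leqslant M\|F(v)\|$ for all $v$, where $M$ is an absolute constant. By Lemma \ref{normalize}, we may take $\phi=\widehat{F}$ and $\kappa=1+2M^2$.
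\end{proof}

\section{Two homeomorphism theorems}

We first recall the classical results on which the classification rests. They are due to Milutin \cite{Milutin}, to Bessaga and Pe\l czy\'{n}ski \cite{BP}, and to Johnson, Lindenstrauss, and Schechtman \cite[Section 3]{JLS}, respectively.

\begin{theorem}\label{classical}
Let $K,L$ be infinite, compact, metrizable spaces.
\begin{enumerate}[(i)]
\item If $K$ is uncountable, then $C(K)\cong C[0,1]$.
\item If $K,L$ are countable, then $C(K)\cong C(L)$ if and only if there is an ordinal $\xi$ such that $CB(K)$ and $CB(L)$ both lie in $(\omega^\xi,\omega^{\xi+1})$.
\item If $C(K)$ is uniformly homeomorphic to $c_0$, then $C(K)\cong c_0$.
\end{enumerate}
\end{theorem}

Together with Samuel's formula, items $(i)$ and $(ii)$ show that for such $K$, the three conditions $C(K)\cong c_0$, $K^{(\omega)}=\varnothing$, and $Sz(C(K))=\omega$ are equivalent.

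\begin{theorem}\label{thmA}
If $K$ is a compact, metrizable space such that $K^{(\omega)}\neq\varnothing$, then $C(K)\sim C[0,1]$.
\end{theorem}

\begin{proof}
For $t\geqslant 0$, let $\Sigma_t:Z\oplus c_0(W)\to c_0(W)$ be the bijection which Lemma \ref{shift} associates with the splitting $(\rho_t,T_t^+,T_t^-)$. The formulas in that lemma express $\Sigma_t$ and $\Sigma_t^{-1}$ in terms of $\rho_t$, $T_t^\pm$, and fixed bounded, linear operators, using only pairing, composition, and coordinatewise application on $c_0$-sums. By Propositions \ref{stable} and \ref{exact}, both families are regular. Thus
\[Z\oplus c_0(W)\sim c_0(W).\]

The space $c_0(W)$ is isometric to $C_0(\Omega)$, where $\Omega$ is the topological sum of countably many copies of each $K_{N_i}$ and countably many singletons. These summands have finite but unbounded Cantor-Bendixson indices. So the one-point compactification $\Omega_\infty$ is a countable, compact, metrizable space with $CB(\Omega_\infty)=\omega+1$. Since $c_0$ is a direct summand of $c_0(W)$,
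\[c_0(W)\cong c_0(W)\oplus\rr\cong C(\Omega_\infty).\]
Either $K$ is uncountable, or it is countable and has the same Cantor-Bendixson index as its disjoint union with $\Omega_\infty$. In both cases, Theorem \ref{classical} gives $C(K)\cong C(K)\oplus c_0(W)$. Therefore
\[C(K)\cong C(K)\oplus c_0(W)\sim C(K)\oplus C(\Delta)\oplus c_0(W)\cong C[0,1],\]
where the last step uses Theorem \ref{classical}$(i)$.
\end{proof}

The function $\theta$ fixed in Section $2$ was arbitrary, so Theorem \ref{modulus} follows from Theorem \ref{thmA} and Proposition \ref{glue}. Theorem \ref{main} follows from Theorem \ref{modulus} and Theorem \ref{classical}. By the remarks after Lemma \ref{normalize}, the next result implies Theorem \ref{spheres}.

\begin{theorem}\label{thmB}
If $K$ is an infinite, compact, metrizable space, then $C(K)\approx c_0$.
\end{theorem}

\begin{proof}
Since $C(K_{N_i})\cong c_0$, Proposition \ref{squeeze} provides norm preserving, homogeneous, bi-Lipschitz bijections $\phi_i:V_i\to c_0$ with $\Lip(\phi_i)\leqslant\kappa$. Then $\phi(w)=(\phi_i(w_i))_{i=0}^\infty$ is a norm preserving, homogeneous bijection of $W$ onto $c_0(c_0)$. By Proposition \ref{exact} with $t=0$, the maps
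\[\widetilde{\rho}(u)=\rho_0(\phi^{-1}(u)),\qquad \widetilde{T}^\sigma(z,u)=\phi\bigl(T_0^\sigma(z,\phi^{-1}(u))\bigr)\]
form a splitting of $c_0(c_0)$ over $Z$. We claim that they are uniformly continuous on the unit ball, and hence on bounded sets.

For $\widetilde{\rho}(u)=\sum_{i=0}^\infty 2^{-i}r_i(\phi_i^{-1}(u_i))$, the terms are Lipschitz and the series converges uniformly on the unit ball. For $\widetilde{T}^\sigma$, recall that the $i^{th}$ coordinate of $T_0^\sigma(z,w)$ depends only on $z,w_0,\ldots,w_i$, and is Lipschitz on the unit ball by Lemma \ref{estimates}$(iii)$. Since $\phi_0^{-1},\ldots,\phi_i^{-1}$ are Lipschitz, the $i^{th}$ coordinate $u_i'$ of $\widetilde{T}^\sigma(z,u)$ is Lipschitz on the unit ball. By Lemma \ref{estimates}$(ii)$, on that ball we also have
\[\|u_i'-u_i\|\leqslant 3\kappa\,2^i\ee_{i-1}\qquad (i\geqslant 2),\]
and the right side tends to $0$. Thus on the unit ball, $\widetilde{T}^\sigma$ is the uniform limit of the Lipschitz maps $(z,u)\mapsto(u_0',\ldots,u_i',u_{i+1},u_{i+2},\ldots)$. This proves the claim.

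It follows that the bijection which Lemma \ref{shift} associates with this splitting is uniformly continuous on bounded sets, as is its inverse. Hence $Z\oplus c_0\approx c_0$. By Theorem \ref{classical},
\[C(K)\cong C(K)\oplus c_0\approx C(K)\oplus Z\oplus c_0\cong Z\oplus c_0\approx c_0.\qedhere\]
\end{proof}

\section{Applications}

We begin with an absorption principle. We use the theorem of Pe\l czy\'{n}ski \cite{Pel} that for compact, metrizable $K$, a separable Banach space which contains an isomorphic copy of $C(K)$ contains a complemented one.

\begin{theorem}\label{absorb}
Let $X$ be a separable Banach space which contains an isomorphic copy of $C(\omega^\omega+)$. Then $X$ is uniformly homeomorphic to $X\oplus C(M)$ for every compact, metrizable space $M$.
\end{theorem}

\begin{proof}
Write $X\cong X_0\oplus C(\omega^\omega+)$. By Theorem \ref{thmA}, both $C(\omega^\omega+)$ and $C(\omega^\omega+)\oplus C(M)$ are related by $\sim$ to $C[0,1]$. Therefore $X\sim X\oplus C(M)$, and Proposition \ref{glue} applies.
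\end{proof}

Results of Alspach \cite{Alspach}, Benyamini \cite{Benyamini}, and Johnson and Zippin \cite{JZ} show that an infinite dimensional, complemented subspace of $C[0,1]$ either is isomorphic to $c_0$ or contains an isomorphic copy of $C(\omega^\omega+)$; see also the survey \cite{Rosenthal}. This allows us to classify all such subspaces uniformly, without knowing their isomorphism types.

\begin{corollary}
Every infinite dimensional, complemented subspace $X$ of $C[0,1]$ is either isomorphic to $c_0$ or uniformly homeomorphic to $C[0,1]$.
\end{corollary}

\begin{proof}
If $X$ is not isomorphic to $c_0$, then by Theorem \ref{absorb} it is uniformly homeomorphic to $X\oplus C[0,1]$. Since $C[0,1]\cong c_0(C[0,1])$, the decomposition method gives $X\oplus C[0,1]\cong C[0,1]$.
\end{proof}

We next return to tensor products. The main theorem of \cite{CGS} states that
\[Sz(C(K)\widehat{\otimes}_\pi C(L))=\max\{Sz(C(K)),Sz(C(L))\}.\]
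For infinite, countable $K$ and $L$, we can now say exactly when this value is determined by the uniform structure.

\begin{corollary}
Let $K,L$ be infinite, countable, compact, Hausdorff spaces, and let $X=C(K)\widehat{\otimes}_\pi C(L)$.
\begin{enumerate}[(i)]
\item If $CB(K)$ and $CB(L)$ are finite, then every Banach space uniformly homeomorphic to $X$ has Szlenk index $\omega$.
\item Otherwise, $X$ is uniformly homeomorphic to spaces of arbitrarily large countable Szlenk index, and also to a space which contains every separable Banach space.
\end{enumerate}
\end{corollary}

\begin{proof}
Item $(i)$ follows from the displayed formula and the theorem from \cite{GKL2} that among separable spaces, the condition $Sz\leqslant\omega$ is preserved by uniform homeomorphisms.

$(ii)$ The displayed formula shows that $X^*$ is separable. Moreover, $X$ contains $C(K)$ and $C(L)$, one of which contains $C(\omega^\omega+)$. Apply Theorem \ref{absorb} with $M=\omega^{\omega^\zeta}+$ for $\zeta<\omega_1$, and with $M=[0,1]$.
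\end{proof}

For two kinds of tensor products, the homeomorphisms themselves can be tensorized.

\begin{corollary}\label{tensor}
Let $K$ be a compact, metrizable space such that $K^{(\omega)}\neq\varnothing$.
\begin{enumerate}[(i)]
\item For every measure $\mu$ and every $1\leqslant p<\infty$, the spaces $L_p(\mu,C(K))$ and $L_p(\mu,C[0,1])$ are uniformly homeomorphic. In particular, so are $L_1(\mu)\widehat{\otimes}_\pi C(K)$ and $L_1(\mu)\widehat{\otimes}_\pi C[0,1]$.
\item For every compact, Hausdorff space $M$, the spaces $C(M\times K)$ and $C(M\times[0,1])$ are uniformly homeomorphic.
\end{enumerate}
\end{corollary}

\begin{proof}
Combine Theorem \ref{thmA} with Propositions \ref{stable}$(iii)$ and \ref{glue}, using the identifications $L_1(\mu)\widehat{\otimes}_\pi X=L_1(\mu,X)$ and $C(M\times K)=C(M,C(K))$.
\end{proof}

\begin{rem}\upshape
For $1\leqslant\xi<\omega_1$, the space $C(\omega^{\omega^\xi}+)$ has an equivalent $\xi$-asymptotically uniformly flat norm \cite[Section 6]{CGS}, and by Theorem \ref{main} it is uniformly homeomorphic to a space which is not Asplund. So the rigidity theorems of \cite{JLS} and \cite{GKL2} have no analogue at any of these ordinals, even within the class of $C(K)$ spaces.

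We have not determined which of the spaces $C(K)\widehat{\otimes}_\pi C(L)$ are uniformly homeomorphic to one another. The proof of Corollary \ref{tensor} does not apply to them, since their norms are not computed pointwise, and the supremum defining $h$ in Proposition \ref{propr} has no evident vector-valued substitute.
\end{rem}

\end{document}
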